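\documentclass[11pt]{article}
\usepackage{latexsym,amsfonts,amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newcommand\bbox{\hfill\rule{4pt}{8pt}\bigbreak}
\newcommand{\eps}{\varepsilon}
\newtheorem{thm}{}[section]
\newcommand{\Proof}{\noindent{\bf Proof.}\ \ }
\newcommand{\claim}[2]{\medskip\noindent(#1) {\em #2}\medskip}

\title{Hadwiger's conjecture is asymptotically true with constant clustering}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Hadwiger conjectured that every graph with no $K_{t+1}$ minor can be partitioned into $t$ stable sets. This is now known to be false, even with $1.4t$ in place of $t$. We prove that for every $\eps>0$, every such graph can be partitioned into at most $(1+\eps)t$ sets, each inducing a subgraph whose components have at most $c$ vertices, where $c$ depends on $\eps$ but not on $t$. The number of sets is asymptotically best possible, since $t-1$ sets do not suffice for any $c$.
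\end{abstract}

\section{Introduction}

Graphs here are finite and simple. A {\em minor} of $G$ is a graph that can be produced from $G$ by deleting vertices, deleting edges and contracting edges. The following question of Hadwiger~\cite{hadwiger} dates from 1943.

\begin{thm}\label{hadwiger}
{\bf (Hadwiger's conjecture.)} Every graph with no $K_{t+1}$ minor has a proper colouring with $t$ colours.
\end{thm}

It holds for $t\le5$ (see~\cite{RST}), but it has recently been disproved~\cite{counter}, and even $1.4t$ colours are not always enough (see~\cite{PW}). On the other hand, Norin and Steiner~\cite{NS} have shown that $O(t)$ colours are enough.

The number $t$ can be rescued by allowing improper colourings. An assignment of colours to vertices has {\em clustering} $c$ if every connected monochromatic subgraph has at most $c$ vertices; so proper colourings are those with clustering $1$. Edwards, Kang, Kim, Oum and Seymour~\cite{EKKOS} proved that $t$ colours suffice if each colour class need only have maximum degree bounded in terms of $t$, and they asked for the same with bounded clustering. Dujmovi\'c, Esperet, Morin and Wood~\cite{DEMW} proved this:

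\begin{thm}\label{DEMW}
For every integer $t\ge0$ there exists $c$ such that every graph with no $K_{t+1}$ minor can be coloured with $t$ colours and clustering $c$.
\end{thm}

In both theorems the colourings get further from being proper as $t$ grows. Our result is that a few more colours remove the dependence on $t$ altogether.

\begin{thm}\label{main}
For every $\eps>0$ there exists $c$ such that for every integer $t\ge0$, every graph with no $K_{t+1}$ minor can be coloured with at most $(1+\eps)t$ colours and clustering $c$.
\end{thm}

Thus the coefficient predicted by Hadwiger is the right one, once single vertices are replaced by components of constant size. It cannot be lowered: by~\cite[1.3]{EKKOS}, for all $t\ge1$ and all $c$ there is a graph with no $K_{t+1}$ minor and no $(t-1)$-colouring with clustering $c$. As far as we know, the only earlier bounds with clustering, or even monochromatic degree, independent of $t$ are those for proper colouring, where Postle and Wood~\cite{PW} obtain $30t$.

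By colouring each monochromatic component injectively, we see that \ref{main} implies the theorem of Norin and Steiner, which we do not use. It does not imply \ref{DEMW}, and we do not know whether $\eps$ can be zero. We use \ref{DEMW} only for values of $t$ bounded in terms of $\eps$.

The proof has two halves. Section~3 deals with graphs that have at most $\exp(t^{1/100})$ vertices, and sections~4--7 show that a minimal counterexample is no larger than this. Earlier work, and the sources of the methods, are discussed in section~8.

\section{Preliminaries}

If $X\subseteq V(G)$, then $G|X$ is the subgraph induced on $X$, and $N(X)$ is the set of vertices outside $X$ with a neighbour in $X$. We call $X$ {\em connected} if $G|X$ is, and two disjoint sets are {\em adjacent} if some edge joins them. A set $Y$ {\em roots a clique} in $G$ if there are disjoint, connected, pairwise adjacent sets $B_y$ $(y\in Y)$ with $y\in B_y$; these are its {\em branch sets}. A {\em $\rho$-sample} contains each vertex independently with probability $\rho$. We write $f(X)$ for $\sum_{v\in X}f(v)$. Logarithms are natural.

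Fix $\eps$ with $0<\eps\le1$, and put
$$\gamma=\eps/1000,\qquad q=\lfloor(1+\eps)t\rfloor,\qquad k=\lceil\gamma t\rceil,\qquad n_0=\exp(t^{1/100}).$$
A graph is {\em small} if it has at most $n_0$ vertices. We shall use a constant $b$, chosen in \ref{small}, and a sufficiently large constant $t_0$; both depend only on $\eps$. Choose $c\ge\max(2b(b+1),7/\gamma)$ so that \ref{DEMW} holds with this $c$ for all $t<t_0$. We prove \ref{main} by induction on $t$. So from now on $t\ge t_0$, and
\begin{equation}\label{ind}
\mbox{every graph with no $K_k$ minor can be coloured with $2k$ colours and clustering $c$.}\tag{$*$}
\end{equation}
Asymptotic notation refers to $t\to\infty$. Implied constants may depend on $\eps$, but never on $c$.

We need the following known results, in which $C$ is an absolute constant.

\begin{thm}\label{sparse}
Let $G$ have no $K_{t+1}$ minor.
\begin{itemize}
\item[(a)] {\rm\cite{Kostochka,Thomason}} $G$ has at most $Ct\sqrt{\log t}\,|V(G)|$ edges.
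\item[(b)] {\rm\cite[2.2]{EKKOS}} If $A$ is stable and its vertices have degree at least $t$, then $|A|\le Ct\sqrt{\log t}\,|V(G)\setminus A|$.
\item[(c)] {\rm\cite{NP}} Disjoint sets $A,B$ are joined by at most $Ct\sqrt{|A||B|\log t}+t(|A|+|B|)$ edges.
\item[(d)] {\rm\cite{AST}} For every $m\ge1$, one can delete at most $Ct^{3/2}|V(G)|/\sqrt m$ vertices so that every remaining component has at most $m$ vertices.
\item[(e)] {\rm\cite{NPS}} If $G$ has average degree at least $k/2$, then it has a $\lceil t/\log t\rceil$-connected subgraph with at most $t\log^2t$ vertices.
\end{itemize}
\end{thm}

Here (d) is the usual iterated form of the separator theorem. For (e), it is shown in~\cite{NPS} that a graph with edge/vertex ratio $d\ge C$, and with no minor of ratio at least $D$, has a subgraph with at most $CD^3/d^2$ vertices and ratio at least $d^2/(CD)$. We combine this with (a), and with Mader's theorem~\cite{Mader} that ratio $2a$ forces an $a$-connected subgraph.

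\begin{thm}\label{conn}
Let $G$ be a graph with $n\ge1$ vertices, and let $a\ge2$ be an integer.
\begin{itemize}
\item[(a)] {\rm\cite{NP}} If $G$ has minimum degree at least $6a$, there is a nonempty set $X$ with $|N(X)|\le3a$, and a matching of $N(X)$ into $X$ whose contraction makes $G|(X\cup N(X))$ $a$-connected.
\item[(b)] {\rm\cite{TW}} If $G$ is $10a$-connected, any $a$ disjoint pairs of vertices can be joined by disjoint paths.
\item[(c)] {\rm\cite{BT,NPS}} If $G$ is $Ca\sqrt{\log a}$-connected, every set of at most $a$ vertices roots a clique.
\item[(d)] {\rm\cite{CGGHK}} If $G$ is $a$-connected and $a\rho^2\ge C\log n$, then with probability at least $1-1/n$, a $\rho$-sample induces a subgraph of connectivity at least $a\rho^2/C$.
\end{itemize}
\end{thm}

The next is the main step in the cut-matching game of Khandekar, Rao and Vazirani~\cite{KRV}. (One projects onto a random line and splits at the median.)

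\begin{thm}\label{KRV}
Let $g\ge2$ be even, and let $x_1,\ldots,x_g$ be points of a Euclidean space, with mean $\bar x$. Then $\{1,\ldots,g\}$ can be split into equal halves so that every perfect matching $M$ between the halves satisfies
$$\sum_{ij\in M}\|x_i-x_j\|^2\ge\frac1{C\log g}\sum_i\|x_i-\bar x\|^2.$$
\end{thm}

We prove \ref{main} in a form that permits precoloured vertices. All colours are taken from $\{1,\ldots,q\}$. To {\em extend} a partial colouring to a set $X$ of uncoloured vertices means to colour $G|X$ with clustering $c$, so that no vertex of $X$ gets the colour of a previously coloured neighbour. Extending to $X$ and then to $X'$ gives an extension to $X\cup X'$.

\begin{thm}\label{strong}
Let $G$ have no $K_{t+1}$ minor, let $Z$ be a clique of $G$, and let $D\subseteq V(G)\setminus Z$ with $|D|\le7t$. Then every colouring of $Z\cup D$, proper or not, that uses at most $\eps t/2$ colours on $D$ extends to the rest of $G$.
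\end{thm}

\section{Small graphs}

We begin by showing that $t$ colours suffice for almost all vertices, with respect to many weightings at once.

\begin{thm}\label{almost}
Let $G$ have no $K_{t+1}$ minor, and let $Z_1,\ldots,Z_t$ be disjoint, possibly empty, sets whose union $Z$ is a clique. Let $b,m\ge1$ be integers, and let $f_1,\ldots,f_m:V(G)\to[0,1]$. Then $V(G)\setminus Z$ can be partitioned into $R,V_1,\ldots,V_t$ such that
\begin{itemize}
\item for each $i$, $V_i$ is not adjacent to $Z_i$, and every component of $G|V_i$ has at most $2b(b+1)$ vertices;
\item for each $j$, $f_j(R)\le 8f_j(V(G))/b+4b(b+1)\log m$.
\end{itemize}
\end{thm}

\Proof
Let $h=b(b+1)$. We build $R$ gradually, and whenever we add a set to $R$ we {\em charge} some set of vertices. Let $F_j$ be the sum of $f_j(B)$ over the sets $B$ charged so far, and put
$$\Psi_j=\exp\left(\frac{f_j(R)}{4h}-\frac{F_j}{bh}\right),\qquad \omega(v)=\sum_j\Psi_jf_j(v).$$
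We shall add $A$ to $R$ and charge $B$ only when $|A|,|B|\le h$ and $\omega(A)\le\omega(B)/b$, for the current weights $\omega$. Since $e^{y/4-x}\le1+(y-x)/2$ for $x,y\in[0,1]$, this does not increase $\sum_j\Psi_j$. So $\Psi_j\le m$ throughout. Each vertex will be charged at most twice, and the second assertion follows.

We also build disjoint connected sets called {\em parts}, each with a label in $\{1,\ldots,t\}$. Initially the parts are the nonempty sets $Z_i$, and $Z_i$ has label $i$. We maintain two properties: adjacent parts have different labels; and for each component $H$ of the graph left by deleting all parts, the parts adjacent to $H$ are pairwise adjacent.

Take such a component $H$. At most $t-1$ parts are adjacent to $H$, so some label is used by none of them, and is available for a new part. If $|V(H)|\le b$, make $V(H)$ a new part. Otherwise let $B$ consist of the $b$ heaviest vertices of $H$. There are two cases.
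\begin{itemize}
\item Suppose that for some part $X$ adjacent to $H$, one component $H'$ of $H\setminus N(X)$ includes $B$. Choose $v\in V(H)\cap N(X)$ with a neighbour $u$ in $H'$, and let $U$ be a minimal connected subset of $V(H')$ including $B\cup\{u\}$. Add $U\cup\{v\}$ to the part $X$. Add $v$ to $R$, and charge $B$; this is allowed since $v\notin B$.
\item Otherwise, let $U$ be a minimal connected subset of $V(H)$ including $B$. It is adjacent to every part adjacent to $H$. Make it a new part.
\end{itemize}
In both cases the two properties are preserved.

By minimality, a breadth-first spanning tree of $G|U$ has at most $b+1$ leaves, so each of its layers has at most $b+1$ vertices. Group the layers into consecutive blocks of $b$, with fewer than $b$ left over. For each block in turn, add its lightest layer to $R$ and charge the block. Now every component of $G|(U\setminus R)$ has at most $2h$ vertices. Moreover, $U$ has no neighbour in any part with the same label, as the parts stood before this step.

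Repeat until every vertex is in a part, and let $V_i$ be the union of the parts with label $i$, with $Z\cup R$ removed. This proves \ref{almost}.~\bbox

To colour $R$ we must find the right weightings. They come from the following, which is the concentrator argument of Kalton and Roberts~\cite{KR}.

\begin{thm}\label{KR}
Let $\mathcal H$ be a set of subsets of a nonempty finite set $V$, such that among any $r$ pairwise disjoint subsets of $V$, one belongs to $\mathcal H$. Let $\delta=1/(30r^2)$. Then there is a probability measure $\mu$ on $V$ such that every set $R$ with $\mu(R)<\delta$ is a union of at most three members of $\mathcal H$.
\end{thm}

\Proof
Suppose not. By the minimax theorem there is an integer $p\ge1$ and a list of sets $R_1,\ldots,R_{rp}$, none of them such a union, with each $v\in V$ in at most $p/(30r)$ of them. Let each index $i$ choose three elements of $\{1,\ldots,p\}$ independently at random. The probability that, for some $j\le p/(30r)$, some $j$ indices choose fewer than $j$ elements altogether is at most
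$$\sum_j\binom{rp}{j}\binom pj(j/p)^{3j}\le\sum_j(e^2rj/p)^j<1.$$
Fix choices for which this does not happen. By Hall's theorem, for each $v$ there is an injection $\phi_v$ sending each $i$ with $v\in R_i$ to one of its choices. Let $R_{ij}=\{v\in R_i:\phi_v(i)=j\}$. For fixed $j$ these sets are pairwise disjoint, so at most $r-1$ of them are not in $\mathcal H$. Hence there exists $i$ with $R_{ij}\in\mathcal H$ for all $j$. But $R_i$ is a union of at most three of these sets, a contradiction. This proves \ref{KR}.~\bbox

\begin{thm}\label{weight}
There is an integer $K$, depending only on $\eps$, with the following property. Let $H$ be small and $Kt$-connected, with no $K_{t+1}$ minor. Then there exists $f:V(H)\to[0,1]$ with $f(V(H))\le Kt$, such that whenever $f(R)<k$, $H|R$ can be coloured with $13k$ colours and clustering $c$.
\end{thm}

\Proof
Let $n=\lceil3/\gamma\rceil$, $r=\binom n2$, $\delta=1/(30r^2)$ and $x=\lfloor k/2\rfloor$. If $K$ is large enough, then by \ref{conn}(d) and the Chernoff bound, $V(H)$ can be partitioned into $U_1,U_2$ such that each $H|U_i$ is $10kr$-connected, and every vertex has at least $2kr$ neighbours in each $U_i$.

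Suppose that $H|U_1$ has $r$ disjoint $K_k$ minors. Index them by the pairs $\{i,j\}\subseteq\{1,\ldots,n\}$, and give $2x$ branch sets of the minor indexed by $\{i,j\}$ the labels $(i,y)$ and $(j,y)$, for $1\le y\le x$. By \ref{conn}(b), using at most $kr$ disjoint paths of $H|U_2$, we can join all branch sets with the same label into one connected set. Any two labels occur together in one of the minors, and $nx\ge t+1$, a contradiction. The same applies to $U_2$.

So \ref{KR} applies to each $U_i$, with $\mathcal H$ the set of subsets that induce no $K_k$ minor. Let $\mu$ be the sum of the two measures it provides, and let $f(v)=\min(1,k\mu(v)/\delta)$. Then $f(V(H))\le2k/\delta\le Kt$ if $K$ is large. If $f(R)<k$, then fewer than $k$ vertices of $R$ have $f(v)=1$, and the others form a set of measure less than $\delta$. That set is a union of six sets inducing no $K_k$ minor, and the result follows from (\ref{ind}). This proves \ref{weight}.~\bbox

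\begin{thm}\label{small}
\ref{strong} holds when $G$ is small.
\end{thm}

\Proof
Starting with $G\setminus D$, repeatedly delete either a vertex of degree less than $6Kt$, or a set $X$ as in \ref{conn}(a) with $a=Kt$. Reversing the order, we obtain a partition $X_1,\ldots,X_n$ of $V(G)\setminus D$ such that each set $Y_j=N(X_j)\cap(X_1\cup\cdots\cup X_{j-1})$ has size at most $6Kt$. Each $G|X_j$ is a single vertex, or a spanning subgraph of a $Kt$-connected minor of $G$. In the latter case \ref{weight} gives a function on $X_j$, which we extend by zero.

Apply \ref{almost} to $G\setminus D$, with these functions and the indicator functions of the sets $Y_j$. Take $b=\lceil100K/\gamma\rceil$, and let the nonempty sets $Z_i$ be the colour classes of $Z$. There are at most $2n_0$ functions, each of total at most $6Kt$, and so $f(R)<k$ for each of them.

Give $V_1,\ldots,V_t$ distinct colours not used on $D$, as follows. If $Z_i$ is nonempty and its colour is not used on $D$, then $V_i$ gets that colour. Otherwise $V_i$ gets a colour not used on $Z\cup D$. At most $t+\eps t/2$ colours have now appeared, so there are $14k$ others. Use these to colour $R\cap X_1,\ldots,R\cap X_n$ in turn. Since $|R\cap Y_j|<k$, at least $13k$ of them are absent from $R\cap Y_j$, and these suffice for $R\cap X_j$ by \ref{weight}. This proves \ref{small}.~\bbox

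\section{Making a clique}

Next we show that if many subgraphs are attached to a common set, then the attachments of one of them can be turned into a clique, with few exceptions, by contracting the others. Let $X,Y$ be disjoint sets of vertices. We say $X$ {\em $\lambda$-serves} $Y$ if there is a random family of disjoint connected sets $B_y$ $(y\in Y)$, with $y\in B_y\subseteq X\cup\{y\}$, such that any two of them are adjacent with probability at least $1/\lambda$.

\begin{thm}\label{clique}
Let $G$ have no $K_{t+1}$ minor, and let $\log t\le\lambda\le t$. Let $S,X_1,\ldots,X_n$ be disjoint subsets of $V(G)$, where $n\ge\exp(\log^6\lambda)(|S|/t+1)$. Suppose that each $X_i$ $\lambda$-serves a set $Y_i\subseteq S$ with $|Y_i|\le2t$. Then there exists $i$ such that in each of the graphs
$$G|(S\cup X_1\cup\cdots\cup X_{i-1}),\qquad G|(S\cup X_{i+1}\cup\cdots\cup X_n),$$
all but at most $20\gamma t$ vertices of $Y_i$ root a clique.
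\end{thm}

\Proof
Let $\ell=\log\lambda$. We may assume that each $|Y_i|\ge k$. Make a graph on $S$ by joining two vertices if some $Y_i$ contains both. Contracting the random sets gives a minor of $G$ containing each edge of this graph with probability at least $1/\lambda$. So by \ref{sparse}(a), all its subgraphs have average degree at most $\lambda^2t$, and we can order $S$ so that each vertex has at most $\lambda^2t$ later neighbours.

Some vertex is among the first $k$ members of $Y_i$ for all $i$ in a set $I_0$ of size at least $nk/|S|\ge\gamma e^{\ell^6}$. Let $S_0$ be its set of later neighbours. For $i\in I_0$ we replace $Y_i$ by $Y_i\cap S_0$, losing at most $k$ vertices.

For nonempty $J\subseteq I_0$ and $v\in S_0$, let $p^J_v$ be the proportion of $i\in J$ with $v\in Y_i$. Choose a nonempty $I\subseteq I_0$ maximizing
$$\Psi(I)=\sum_{v\in S_0}p^I_v\log p^I_v+t\ell^{-4}\log|I|,$$
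and write $p_v=p_v^I$. Since $\sum_vp^J_v\le2t$ and $|S_0|\le\lambda^2t$, the sum in $\Psi(J)$ always lies between $-5t\ell$ and $0$. Hence $|I|\ge|I_0|e^{-5\ell^5}\ge\lambda^{20}$. Say $v$ is {\em $J$-deviant} if $|p^J_v-p_v|>\gamma p_v$.

\claim{1}{If $J\subseteq I$ and $|J|\ge\lambda^{-4}|I|$, the sum of $p_v+p_v^J$ over all $J$-deviant $v$ is at most $t\ell^{-2}$.}

Let $|J|=\pi|I|$; we may assume $\pi<1$. Put $d(x,y)=x\log(x/y)-x+y\ge0$. The inequality $\pi\Psi(J)+(1-\pi)\Psi(I\setminus J)\le\Psi(I)$ gives
$$\sum_v\left(\pi d(p_v^J,p_v)+(1-\pi)d(p_v^{I\setminus J},p_v)\right)\le t\ell^{-4}\pi\log(e/\pi).$$
Thus $\sum_vd(p_v^J,p_v)\le5t\ell^{-3}$. Since $d(x,y)=\Omega(x+y)$ when $|x-y|>\gamma y$, this proves (1).

\medskip
Let $I^-$ and $I^+$ consist of the first and last $\lceil|I|/3\rceil$ members of $I$. Discard from $S_0$ all $v$ that are $I^-$-deviant or $I^+$-deviant, or have $p_v<\lambda^{-3}$. The sum of $p_v$ over these is $o(t)$. Partition the remaining vertices into $O(\ell)$ classes $Q$, each with a number $p=p(Q)\ge\lambda^{-3}$ such that $p\le p_v\le(1+\gamma)p$ for all $v\in Q$. By (1), for each $Q$, fewer than $\lambda^{-4}|I|$ indices $i\in I$ violate
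$$|Y_i\cap Q|\le(1+\gamma)^2p|Q|+t\ell^{-2}.$$
So, using Markov's inequality, we can choose $i\in I\setminus(I^-\cup I^+)$ such that this holds for all $Q$, and $Y_i$ contains at most $\gamma t$ discarded vertices.

In each $Y_i\cap Q$ choose as many {\em centres} as possible, but no more than $(p|Q|-3t\ell^{-2})/(1+4\gamma)$, and none if this is negative. At most $7\gamma p|Q|+O(t\ell^{-2})$ vertices of $Y_i\cap Q$ are left over. Since $\sum_Qp|Q|\le2t$, all but at most $20\gamma t$ vertices of the original $Y_i$ are centres. By symmetry, it suffices to show that the centres root a clique using $S$ and the sets $X_h$ $(h\in I^-)$. Call a pair of vertices {\em frequent} if it is included in $Y_h$ for at least $\lambda^{-7}|I|$ values of $h\in I^-$.

\claim{2}{There are disjoint sets $A_y\subseteq S_0$ of size at most $2\lambda^3$, one containing each centre $y$, such that $y$ forms a frequent pair with every other member of $A_y$, and $A_y$ meets $Y_h$ for at least $(1/2+\gamma)|I^-|$ values of $h\in I^-$.}

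Fix $Q$, and let $j=\lfloor(1+4\gamma)/p\rfloor$. For each centre $y\in Q$ we start with $A_y=\{y\}$, and enlarge it within $Q$ to size at most $j$. At all times, at least $3t\ell^{-2}/p$ vertices of $Q$ are unused. Let
$$J_1=\{h\in I^-:y\in Y_h\},\qquad J_2=\{h\in I^-:A_y\cap Y_h=\emptyset\}.$$
Thus $|J_1|\ge(1-\gamma)p|I^-|$. While $|A_y|<j$ and $|J_2|\ge|I^-|/3$, add to $A_y$ an unused vertex of $Q$ that is neither $J_1$-deviant nor $J_2$-deviant. One exists by (1), and it forms a frequent pair with $y$. When we stop,
$$|J_2|/|I^-|\le\max\left(1/3,\ (1-(1-\gamma)p)^j\right).$$
If $j=1$ then $(1-\gamma)p\ge1/2+\gamma$. If $j\ge2$ then $(1-\gamma)p\ge1/(j+1)$, and the power is at most $4/9$. This proves (2).

\medskip
Any two of the sets $A_y$ both meet $Y_h$ for at least $2\gamma|I^-|$ values of $h\in I^-$, and so there is a frequent pair with one vertex in each. Now contract the random sets of $X_h$, independently for $h\in I^-$. A frequent pair fails to become adjacent with probability at most $\exp(-\lambda^{12})$, and $S_0$ has at most $t^6$ pairs. So in some outcome all frequent pairs become adjacent, and then the sets $A_y$ are connected and pairwise adjacent. This proves \ref{clique}.~\bbox

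\section{A minimal counterexample}

Suppose that \ref{strong} is false. Until the end of section~7, let $G,Z,D$, with a colouring of $P=Z\cup D$, be a counterexample with $|V(G)\setminus P|$ minimum. Thus $|P|\le8t$. Every vertex outside $P$ has degree at least $q$, since otherwise we could colour it last.

\begin{thm}\label{reduce}
Let $X$ be a proper subset of $V(G)\setminus P$, and let $D'\subseteq N(X)$ with $|D'|\le6t$. Suppose that all but at most $200\gamma t$ vertices of $N(X)\setminus D'$ root a clique in $G\setminus(X\cup D')$. Then every colouring of $N(X)$ that uses at most $k$ colours on $D'$ extends to $X$. In particular, if $D'=\emptyset$ then $X=\emptyset$.
\end{thm}

\Proof
Discard each branch set that contains one of the exceptional vertices, and contract the others onto their roots. This shows that $G|(X\cup N(X))$, with the remaining roots made into a clique, is a minor of $G$. The other vertices of $N(X)$ number at most $7t$, and use at most $400\gamma t+k\le\eps t/2$ colours. So the first assertion follows from minimality. If $D'=\emptyset\ne X$, we can extend the colouring of $P$ to the rest of $G\setminus X$ by minimality, and then to $X$, a contradiction. This proves \ref{reduce}.~\bbox

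For $1\le i\le4$ let $L_i=\exp((\log\log t)^{10^i})$, and write $L=L_2$. These numbers are all $t^{o(1)}$, and each exceeds any fixed power of $\log t$ and of its predecessors.

\begin{thm}\label{count}
If $P\subseteq S\subseteq V(G)$, then at most $L_1(|S|/t+1)$ components of $G\setminus S$ have minimum degree more than $k$.
\end{thm}

\Proof
Let $H$ be such a component. Apply \ref{conn}(a) to $H$ with $a=\lfloor k/6\rfloor$. We obtain a set $X$ with at most $k/2$ neighbours in $H\setminus X$, and hence $|X|>k/2$. Let $h=\lceil4t/k\rceil$. Assign vertices of $S$, one at a time, to neighbours in $X$, with at most $h$ assigned to each vertex, until $2t$ are assigned or no more can be. Let $Y$ be the set of assigned vertices.

We claim that $V(H)$ $(\log^5t)$-serves $Y$. Let each vertex of $X$ that is used choose an {\em owner} at random from the vertices assigned to it. With probability $1/2$, put each used vertex in the set $B_y$ of its owner $y$. Then two vertices assigned to the same place have adjacent sets with probability at least $1/h$. Otherwise, choose $\lfloor t/\log^2t\rfloor$ used vertices at random, or all of them if there are fewer. They root a clique in $H$, by \ref{conn}(c) applied to the $a$-connected minor; give each branch set to the owner of its root. Then two vertices assigned to different places have adjacent sets with probability $\Omega(\log^{-4}t)$. This proves the claim.

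If there are too many components, then by \ref{clique} we can choose $H$ so that all but at most $20\gamma t$ vertices of $Y$ root a clique in $G\setminus V(H)$. Since $G$ has no $K_{t+1}$ minor, $|Y|<2t$. Let $X'$ be the set of vertices of $X$ with fewer than $h$ vertices assigned to them. Then $|X\setminus X'|\le k/2$, so $X'\ne\emptyset$. Also $N(X')\cap S\subseteq Y$ and $|N(X')\setminus S|\le k$, contrary to \ref{reduce}. This proves \ref{count}.~\bbox

Let us say a non-null graph $H$ is {\em tough} if for every $S\subseteq V(H)$,
\begin{itemize}
\item[(T1)] at most $L|S|$ vertices of $H\setminus S$ have degree at most $k$ in $H\setminus S$; and
\item[(T2)] at most $1+L|S|/t$ components of $H\setminus S$ have at least $k/2$ vertices.
\end{itemize}

\begin{thm}\label{pieces}
Let $P\subseteq T_0\subseteq V(G)$, and let $s\ge\max(|T_0|,t)$. Then there exists $T\supseteq T_0$ with $|T|\le s\log^2t$, such that $G\setminus T$ has at most $Ls/t$ components, and they are all tough.
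\end{thm}

\Proof
Start with $T'=T_0$ and $U=\emptyset$. While some component $H$ of $G\setminus(T'\cup U)$ has a set $S$ violating (T1) or (T2), choose one such violation and add $S$ to $T'$. If it is a violation of (T1), also add to $U$ all vertices of degree at most $k$ in $H\setminus S$. When this stops, let $T=T'\cup U$. Let $s_1$ and $s_2$ be the numbers of vertices added to $T'$ in steps of the two kinds.

At most $k|U|$ edges of $G\setminus T'$ have an end in $U$. So at least half the vertices of $U$ have at least $q-4k\ge(1+\eps/2)t$ neighbours in $T'$. By \ref{sparse}(c), $|U|=O(|T'|\log t)$. Hence $s_1\le|U|/L=o(|T'|)$.

To bound $s_2$, we keep a family of disjoint sets, initially empty, such that each current component is included in a member or disjoint from all members. At a step of the second kind, remove the member including $V(H)$, if there is one, and insert the vertex sets of the components of $H\setminus S$ that have at least $k/2$ vertices. The final family has at least $Ls_2/t$ members. Each is a subset of $T$ or includes a component of $G\setminus T$, and these components have minimum degree more than $k$. So by \ref{count},
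$$Ls_2/t\le2|T|/k+L_1(|T|/t+1),$$
and $s_2=o(|T'|+t)$. It follows that $|T'|\le2s$ and $|T|\le s\log^2t$. The number of components is bounded by \ref{count}. This proves \ref{pieces}.~\bbox

\section{Tough graphs}

In this section we show that small tough graphs keep their linkages under sampling, and deduce a bound on their tree-width.

\begin{thm}\label{basic}
Let $H$ be tough. Then $H$ has minimum degree more than $k$, and is $\lfloor t/L\rfloor$-connected. Moreover, let $S\subseteq V(H)$ and $0<x\le t$, and suppose that there are $j$ disjoint sets of at least $x$ vertices, such that no component of $H\setminus S$ meets two of them. Then $j\le1+3L|S|/x$.
\end{thm}

\Proof
The degree bound is (T1) with $S=\emptyset$, and the connectivity then follows from (T2). At most $1+L|S|/t$ of the $j$ sets meet a component of $H\setminus S$ with at least $k/2$ vertices. By (T1), the others have at most $(L+1)|S|$ vertices in total. This proves \ref{basic}.~\bbox

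\begin{thm}\label{sample}
Let $H$ be small and tough, let $s\ge t^{0.9}$ be an integer, and let $T\subseteq V(H)$ with $|T|\le s$. Let $A_0,B_0\subseteq V(H)\setminus T$ be joined by $p$ disjoint paths of $H\setminus T$. Suppose that either
\begin{itemize}
\item[(a)] $\rho=\log^{-5}t$, $p\ge L^2s$ and $p'=s$; or
\item[(b)] $\rho=1-L^{-2}$, $p\le s$ and $p'=p-\gamma s$.
\end{itemize}
Let $R$ be a $\rho$-sample. Then with probability at least $1-\exp(-t^{0.1})$, there are at least $p'$ disjoint paths between $A_0$ and $B_0$ in $H|(R\setminus T)$.
\end{thm}

\Proof
There are too many cuts for a union bound, so we count their traces on a much sparser sample. Let $\Phi$ be a $t^{-1/2}$-sample of $R$. For $J\subseteq V(H)$, let $\Gamma(J)$ be the set of all vertices with a neighbour in $J$.

\claim{1}{With probability at least $1-\exp(-t^{0.4})$, the following holds. For every integer $x\ge s$ and every set $S$ with $|S|\le x$, at most $t^{-0.4}x$ vertices of $\Phi$ have at most $k/2$ neighbours outside $S$.}

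Given $S$, build a set $J$ greedily from the vertices with at most $k/2$ neighbours outside $S$, adding one as long as it enlarges $\Gamma(J)$ by more than $k$. Then $|J|\le2x/k$ and $|\Gamma(J)|\le2x$. All these vertices lie in the set $J^*$ of vertices with at most $k$ neighbours outside $\Gamma(J)$, and $|J^*|\le2(L+1)x$ by (T1). For fixed $x$ and $J$, the Chernoff bound shows that $|J^*\cap\Phi|>t^{-0.4}x$ with probability at most $\exp(-t^{-0.4}x)$. There are at most $(n_0+1)^{2x/k}$ choices of $J$, and (1) follows.

\medskip
A {\em type} is a partition $(\Phi_A,\Phi_0,\Phi_B)$ of $\Phi$ such that $|\Phi_0|\le t^{-0.4}s$, and at most $L^{3/2}s$ vertices of $H$ are outside $\Gamma(\Phi_A\cup\Phi_B)$. For each type, fix a largest set of disjoint paths of $H\setminus T$ between $A_0\cup\Gamma(\Phi_A)$ and $B_0\cup\Gamma(\Phi_B)$, with each path minimal, in a way that depends only on the type. Their number $\nu\ge p$ is the {\em order} of the type. Altogether they have at most $L^{3/2}s$ internal vertices. The type is {\em bad} if fewer than $p'$ of its paths lie within $R$.

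\claim{2}{If $\Phi$ is as in (1), there are at most $\exp(t^{-1/3}(\nu+s))$ types of order $\nu$.}

Fix $\Phi_0$, and suppose that the sets $\Phi_A$ of the types of order $\nu$ shatter a set of $d$ vertices. We can choose $\lceil\log_2d\rceil$ of these types so that any two of the $d$ vertices are on opposite sides in one of them. Menger's theorem gives a cut of size $\nu$ for each; let $S$ be the union of these cuts and $T$. Then $|S|\le x$, where $x=\lceil t^{0.02}\rceil(\nu+s)$, and no component of $H\setminus S$ contains neighbours of two of the $d$ vertices. By (1) and \ref{basic},
$$d\le t^{-0.4}x+1+6Lx/k\le t^{-0.37}(\nu+s).$$
By the Sauer--Shelah lemma, there are at most $(n_0+1)^{t^{-0.37}(\nu+s)}$ types of order $\nu$ with this $\Phi_0$. There are at most $(n_0+1)^{t^{-0.4}s}$ choices of $\Phi_0$, and (2) follows.

\claim{3}{The probability that there is a bad type is at most $2\exp(-t^{0.4})$.}

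Condition on a set $\Phi$ as in (1). The other vertices belong to $R$ independently, with probability at least $\rho-t^{-1/2}$. Consider a type of order $\nu$.

In case (a), at least $\nu/2$ of its paths have at most two vertices, and $s\le\nu/L^2$. So it is bad with probability at most $\exp(-\rho^2\nu/32)$.

In case (b), its paths have at most $L^{3/2}(\nu+s)$ vertices, and the expected number of these outside $R$ is $o(\nu+s)$. For the type to be bad, at least $\nu-p+\gamma s\ge\gamma(\nu+s)/2$ of them must be outside $R$. This has probability at most $\exp(-\gamma(\nu+s)/2)$.

Now (3) follows from (2), by summing over $\nu$.

\medskip
By the Chernoff bound, with probability at least $1-\exp(-t^{1/2})$, every set $J$ with $|\Gamma(J)|\ge k|J|$ satisfies $|\Gamma(J)\cap R|\ge\rho|\Gamma(J)|/2$. Fix such an $R$, and suppose that the conclusion of the theorem fails for it. By (3), it suffices to show that, given this $R$, a bad type exists with probability at least $1/2$.

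By Menger's theorem, $R\setminus T$ has a partition $(A,S,B)$ with $|S|<p'$, such that $A,B$ are not adjacent, $A_0\cap B=\emptyset$ and $B_0\cap A=\emptyset$. Call a vertex {\em lost} if it has fewer than $\rho k/10$ neighbours in $A\cup B$. Build $J$ greedily from the lost vertices, as in (1). Then
$$\rho|\Gamma(J)|/2\le|\Gamma(J)\cap R|\le2s+\rho k|J|/10\le2s+\rho|\Gamma(J)|/10,$$
so $|\Gamma(J)|\le5s/\rho$. Every lost vertex has at most $k$ neighbours outside $\Gamma(J)$, so by (T1) there are at most $L^{3/2}s$ of them.

With probability at least $1/2$, every vertex that is not lost has a neighbour in $\Phi\cap(A\cup B)$, and $|\Phi\cap(S\cup T)|\le t^{-0.4}s$. Then $(\Phi\cap A,\Phi\cap(S\cup T),\Phi\cap B)$ is a type. Any of its paths that lies within $R$ runs from $A\cup S$ to $B\cup S$, and so meets $S$. Hence the type is bad. This proves \ref{sample}.~\bbox

\begin{thm}\label{width}
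Every small tough graph $H$ with no $K_{t+1}$ minor has tree-width less than $L_3t$.
\end{thm}

\Proof
Suppose not. Let $k_0=\lceil t/\log t\rceil$, $k_1=t/L^2$ and $k_2=\lfloor t/L^4\rfloor$. Let $n$ be the least even integer with $nk_2\ge12t$, and let $g=2n^2$.

By~\cite{RS}, $H$ has a tangle $\mathcal T$ of order $\theta\ge L_3t/2$. We write its members as pairs $(A,B)$ of vertex sets, with $A$ the small side; thus $|B|\ge\theta$. For $|X|<\theta/2$, let $\kappa(X)\le|X|$ be the least order of a member of $\mathcal T$ with $X\subseteq A$. If $(A,B),(A',B')\in\mathcal T$, then $(A\cup A',B\cap B')$ and $(A\cap A',B\cup B')$ have the same total order as these two, and each belongs to $\mathcal T$ if its order is less than $\theta$. In particular $\kappa$ is submodular.

\claim{1}{There are disjoint sets $J_1,\ldots,J_g$ of size at most $t\log^2t$, each inducing a $k_0$-connected subgraph, such that $\kappa(J_1\cup\cdots\cup J_i)\ge\kappa(J_1\cup\cdots\cup J_{i-1})+k_1$ for each $i$.}

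Let $X$ be the union of the sets chosen so far. Let $\mathcal A$ be the set of members $(A,B)$ of $\mathcal T$ with $X\subseteq A$ and with order at most $\kappa(X)+k_1$. Let $j_0=\lceil gt\log^2t/k_1\rceil$. By uncrossing repeatedly, the union of the small sides of any $j\le j_0$ members of $\mathcal A$ is the small side of a member of $\mathcal T$ of order at most $\kappa(X)+jk_1\le2j_0k_1$.

Choose $j\ge1$ and $(A_1,B_1),\ldots,(A_j,B_j)\in\mathcal A$ maximizing $|A_1\cup\cdots\cup A_j|-jk_0$. Suppose that $j\ge j_0$. Each $A_i$ includes a set $A_i'$ of $k_0$ vertices that lie in none of the others. Take $\lceil\log_2j_0\rceil$ subsets of $\{1,\ldots,j_0\}$ that together separate all pairs, and let $S$ be the union of the cutsets of the corresponding unions. Then $|S|\le j_0k_1\log t$, and no component of $H\setminus S$ meets two of $A_1',\ldots,A_{j_0}'$. By \ref{basic}, $j_0\le1+3j_0\log^2t/L$, a contradiction.

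So $j<j_0$, and $A=A_1\cup\cdots\cup A_j$ is the small side of some $(A,B)\in\mathcal T$ of order at most $2j_0k_1=L^{O(1)}t$. Since $|B|\ge\theta$, (T1) implies that $H|(B\setminus A)$ has average degree at least $k/2$. Let $J$ be the vertex set of a subgraph of it as in \ref{sparse}(e). Since $|J|>k_0$, the maximality above shows that no member of $\mathcal A$ has $J$ on its small side. So $\kappa(X\cup J)>\kappa(X)+k_1$. This proves (1).

\medskip
For $I\subseteq\{1,\ldots,g\}$ let $J_I=\bigcup_{i\in I}J_i$. By submodularity, $\kappa(J_I)\ge k_1|I|$. So by Menger's theorem, for disjoint $I,I'$ there are at least $k_1\min(|I|,|I'|)$ disjoint paths between $J_I$ and $J_{I'}$.

Let $r=\lceil10C\log^2g\rceil\le\log t$. Choose disjoint random sets $R_1,\ldots,R_r$, each a $(\log^{-5}t)$-sample. By \ref{sample}(a), and since $r3^g=o(\exp(t^{0.1}))$, we may assume that for all $h$ and all disjoint $I,I'$, there are $k_2\min(|I|,|I'|)$ disjoint paths between $J_I$ and $J_{I'}$ within $R_h$. We may also assume that each $J_i$ has at most $2t/\log^2t$ vertices in $R=R_1\cup\cdots\cup R_r$.

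\claim{2}{For each $h$ and each split of $\{1,\ldots,g\}$ into equal halves $I,I'$, there are disjoint paths within $R_h$ between $J_I$ and $J_{I'}$, with exactly $k_2$ ends in each $J_i$.}

For each $i$, add to $H|R_h$ a group of $k_2$ new vertices, adjacent to all of $J_i\cap R_h$. Suppose that a set separating the groups of $I$ from those of $I'$ includes exactly $a$ whole groups. Then it contains at least $k_2(g/2-a)$ old vertices, and so has size at least $k_2g/2$. Now (2) follows from Menger's theorem.

\medskip
We shall apply (2) once for each $h$. The paths obtained form the edges of a multigraph $M$ on $\{1,\ldots,g\}$. The line graph of $M$ is a minor of $H$. Indeed, the $rk_2$ ends of paths in $J_i$ have distinct neighbours in $J_i\setminus R$, and these root a clique in $H|(J_i\setminus R)$ by \ref{conn}(c).

It remains to choose the splits. Start with $k_2$ units of commodity $i$ at each vertex $i$ of $M$, and let $x_i\in\mathbb R^g$ record the current proportions of the commodities at $i$. In round $h$, take the split given by \ref{KRV}, apply (2), and let each vertex send half its contents in equal shares along its $k_2$ new edges. Each vertex still holds $k_2$ units, and each new edge has carried one unit in total.

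The new edges form a union of $k_2$ perfect matchings. So by convexity, $\sum_i\|x_i-\bar x\|^2$ is multiplied in each round by at most $1-1/(2C\log g)$. After $r$ rounds it is at most $1/(4g^2)$, and then every vertex holds at least $k_2/(2g)$ units of every commodity. This flow follows at most $g^{r+1}=t^{o(1)}$ different sequences of vertices. Rounding down the amount on each, we obtain at least $k_2/(3g)$ walks in $M$ between every two vertices, all edge-disjoint.

Arrange $n^2$ vertices of $M$ in an $n\times n$ array. For half of the other $n^2$ vertices $v$, group the walks from $v$ to the array into {\em stars}, each consisting of one walk to every vertex of some row. For the other half do the same with columns. There are at least $(n^3/2)k_2/(3g)\ge t$ stars of each kind. They are connected and edge-disjoint, and any two of different kinds share a vertex. So the line graph of $M$ has a $K_{t,t}$ minor, and hence a $K_{t+1}$ minor, a contradiction. This proves \ref{width}.~\bbox

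\section{The proof}

We can now finish. We shall find a long sequence of nested cuts in $G$, and a set $W$ between two of them whose neighbours on each side can nearly all be made into a clique. A cut through the middle of $W$ can be coloured with very few colours, and then \ref{reduce} applies to both halves.

\medskip
\noindent{\bf Proof of \ref{strong}.}\ \
By \ref{small}, $|V(G)|>n_0$. By \ref{sparse}(d) and \ref{pieces}, there exists $T\supseteq P$ with $|T|\le t^3|V(G)|/\sqrt{n_0}$, such that every component of $G\setminus T$ is small and tough. By \ref{width}, $G\setminus T$ has tree-width less than $L_3t$.

\claim{1}{Let $X\subseteq V(G)\setminus T$ and $s\ge\max(t,|N(X)\cup P|)$, with $|X|\ge t^6s$. Then $X$ has a connected subset $X'$ with $|X|/(t^6s)\le|X'|\le|X|/2$ and $|N(X')|\le3L_3t$.}

Let $m=t^3s$. In an optimal rooted tree-decomposition of $G|X$, choose at most $m$ nodes such that deleting their bags leaves only components with at most $|X|/m$ vertices. Add the lowest common ancestors of all pairs of these nodes, and let $S$ be the union of the resulting bags, of which there are at most $2m$. Then $|S|\le3mL_3t$, and each component of $G|(X\setminus S)$ has at most $2(L_3t+1)$ neighbours in $S$.

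By \ref{pieces} applied to $S\cup N(X)\cup P$, there are at most $t^5s$ such components. So those with at least $|X|/(t^6s)$ vertices cover half of $X$, and there are at least $m/2$ of them. Contracting each and applying \ref{sparse}(b), we find that one has fewer than $t$ neighbours in $N(X)$. This proves (1).

\medskip
By (1) with $X=V(G)\setminus T$, there is a component $H$ of $G\setminus T$ and a set $X^*\subseteq V(H)$ with $|X^*|\ge n_0^{1/3}$ and $|N(X^*)|\le3L_3t$. Call $X\subseteq X^*$ a {\em region} if $|N(X)|\le3L_3t$. Let $u=\lceil L_4\rceil$ and $\ell=u^2$.

\claim{2}{There is an integer $w$ with $200\gamma t\le w\le3L_3t$, and there are regions $X_0\supseteq\cdots\supseteq X_\ell$, each at most half as large as its predecessor, such that $|X_\ell|\ge t^8$, each $|N(X_j)|\le w$, and $|N(X)|\ge(1-\gamma)w$ for every $X\subseteq X_0$ with $|X|\ge|X_\ell|/t$.}

Let $M_0=t^8$ and $M_{i+1}=M_i^{\ell+2}$. For $i\le\log^2L_3$ we have $\log M_i=t^{o(1)}$, and so $M_i^2\le|X^*|$. For these $i$, let $w_i$ be minimum such that every region $X$ with $|X|\ge M_i^2$ has a subset $X'$ with $|X|/M_i\le|X'|\le|X|/2$ and $|N(X')|\le w_i$. Then $w_i\le3L_3t$ by (1) with $s=t^2$, and $w_i\ge200\gamma t$ by \ref{reduce}. Hence $w_{i+1}\ge(1-\gamma)w_i$ for some $i$.

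Let $w=w_i$. There is a region $X$ with $|X|\ge M_{i+1}^2$, such that $|N(X')|\ge w_{i+1}$ for every $X'\subseteq X$ with $|X|/M_{i+1}\le|X'|\le|X|/2$. Starting from $X$, apply the definition of $w_i$ repeatedly to obtain $X_0,\ldots,X_\ell$. Since $|X_\ell|\ge M_i|X|/M_{i+1}$, this proves (2).

\medskip
Let $S_j=N(X_j)$. Both $X_j$ and $X_j\cup S_j$ decrease with $j$. So as $j$ increases, each vertex {\em moves} at most twice: it can only pass from $X_j$ to $S_j$, or from one of these to the rest of the graph.

For $1\le i\le u$, the $i$th {\em block} is the interval of indices from $a=(i-1)u$ to $a+u$. In each block we make the following choices. Apply \ref{pieces} to $P\cup S_a\cup S_{a+u}$, obtaining $T_i$. For each component $Q$ of $G\setminus T_i$, let the vertices of $T_i$ in turn {\em mark} $\lceil L^3\rceil$ neighbours in $Q$ that are not yet marked, or all of them if there are fewer. A vertex that marks the full number is {\em rich} for $Q$. Let $T_i^+$ consist of $T_i$ and all marked vertices; then $|T_i^+|\le L_3^3t$.

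Since $u/L_3^3\to\infty$, the block has a subinterval, of any prescribed constant length, during which at most $\gamma t$ vertices of $T_i^+$ move. By Ramsey's theorem we can choose $x<y<y'<z$ in it, such that the sizes of the six pairwise intersections of $S_x,S_y,S_{y'},S_z$ differ by at most $\gamma w$. All six include $S_x\cap S_z$. Put $U=X_x\setminus(X_z\cup S_z)$ and
$$E=(T_i^+\cap U)\cup\Big(\big((S_x\cap S_y)\cup(S_y\cap S_{y'})\cup(S_{y'}\cap S_z)\big)\setminus(S_x\cap S_z)\Big).$$
Then $|E|\le\gamma t+3\gamma w$. Since $|U|\ge|X_\ell|$ and $G\setminus T_i$ has $o(t)$ components, we can choose a component $Q_i$ such that $W_i=(V(Q_i)\cap U)\setminus E$ has size at least $|X_\ell|/t$. We note that
\begin{itemize}
\item $V(Q_i)\subseteq X_a\setminus(X_{a+u}\cup S_{a+u})$, and so $Q_1,\ldots,Q_u$ are disjoint;
\item $N(W_i)\subseteq S_x\cup S_z\cup E$; and
\item every vertex of $N(W_i)$ belongs to $Q_i$ or is rich for $Q_i$, since no vertex of $W_i$ is marked.
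\end{itemize}

\claim{3}{There are at least $(1-2\gamma)w$ disjoint paths between $S_0$ and $S_\ell$, called {\em strands}, and sets $F_i\subseteq V(Q_i)$ disjoint from them, with the following property. For each $i$, any set of at most $t/L^7$ vertices of $N(W_i)$ has a system of distinct neighbours in $F_i$ that roots a clique in $G|F_i$.}

Suppose that a set $S$ with $|S|<(1-\gamma)w$ separates $S_0$ from $S_\ell$ in $G|(X_0\cup S_0)$. Let $X$ be the union of the components of $G|((X_0\cup S_0)\setminus S)$ that do not meet $S_0$. Then $X_\ell\setminus S\subseteq X\subseteq X_0$ and $N(X)\subseteq S$, contrary to (2). So there are at least $(1-\gamma)w$ disjoint paths from $S_0$ to $S_\ell$, each lying in $X_0$ except for its first vertex.

Let $A_0$ be the set of second vertices of those paths that have more than one vertex, and let $F$ be an $L^{-2}$-sample of $V(H)$. Apply \ref{sample}(b) to $A_0$ and $S_\ell\setminus S_0$, with $s=w$ and with $S_0\cap V(H)$ as the deleted set. With probability $1-o(1)$ there are at least $|A_0|-\gamma w$ disjoint paths from $A_0$ to $S_\ell$ within $X_0\setminus F$. We restore their first vertices, and add the one-vertex paths, to obtain the strands.

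Let $F_i=F\cap V(Q_i)$. By \ref{basic}, \ref{conn}(d) and the Chernoff bound, with probability $1-o(1)$ the following hold for all $i$: the graph $G|F_i$ has connectivity at least $t/L^6$; every vertex of $Q_i$ has at least $t/L^6$ neighbours in $F_i$; and every vertex rich for $Q_i$ has marked a vertex of $F_i$. Given vertices of $N(W_i)$, choose distinct neighbours for the rich ones first, and then greedily for the others, and apply \ref{conn}(c). This proves (3).

\medskip
Every strand meets every $S_j$, and $|S_j|\le w$. So for each $j$, at most $2\gamma w$ strands meet $S_j$ more than once, and all but at most $4\gamma w$ vertices of $S_j$ lie on strands that meet it exactly once. Let $Y_i$ be the set of strands that meet $N(W_i)$. By (2),
$$(1-\gamma)w\le|N(W_i)|\le2|Y_i|+11\gamma w+\gamma t,$$
and so $|Y_i|\ge w/3$.

Form a minor of $G$ from the strands and the sets $F_i$, by contracting each strand to a vertex and deleting all edges between strands. By (3), choosing $\lfloor t/L^7\rfloor$ strands at random shows that in this minor, $F_i$ $L^{15}$-serves any subset of $Y_i$ of size $\min(|Y_i|,2t)$. Apply \ref{clique} to such subsets, with $S$ the set of strands, and fix the index $i$ that it provides. Since there is no $K_{t+1}$ minor, $|Y_i|<2t$. Thus the subset is all of $Y_i$, and $w\le6t$. Write $W=W_i$, and let $x,y,y',z,E$ be those of the $i$th block. Then $|E|\le19\gamma t$.

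\claim{4}{For $j=x$ and for $j=z$, all but at most $56\gamma t$ vertices of $N(W)\cap S_j$ root a clique in $G\setminus W$.}

All but at most $20\gamma t$ members of $Y_i$ root a clique using strands and $F_1,\ldots,F_{i-1}$. The latter sets, and all their neighbours, are outside $X_x$. Discard the branch sets containing a strand that meets $S_x$ more than once. For every other strand, its vertices outside $X_x$ form a path, ending at its unique vertex in $S_x$; replace the strand by this path. The branch sets remain connected and pairwise adjacent. So all but at most $20\gamma t+6\gamma w\le56\gamma t$ vertices of $N(W)\cap S_x$ root a clique in $G\setminus X_x$. For $j=z$ we argue in the same way within $X_z\cup S_z$, using $F_{i+1},\ldots,F_u$. This proves (4).

\medskip
Partition $W$ into
$$W^0=W\cap S_y,\qquad W^-=W\setminus(X_y\cup S_y),\qquad W^+=W\cap X_y.$$
The sets $W^-$ and $W^+$ are not adjacent.

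Since $W$ is disjoint from $E\cup S_x$, it is disjoint from $S_y\cap S_{y'}$. So $W^0\cup W^-$ is disjoint from $X_{y'}\cup S_{y'}$. Consequently each of its neighbours in $S_z$ belongs to $S_{y'}$, and hence to $S_x\cup E$. Similarly, each neighbour of $W^+$ in $S_x$ belongs to $S_y$, and hence to $S_z\cup E$. Therefore
$$N(W^0\cup W^-)\setminus W\subseteq(N(W)\cap S_x)\cup E,\qquad N(W^+)\setminus W\subseteq(N(W)\cap S_z)\cup E.$$

By minimality, the colouring of $P$ extends to the rest of $G\setminus W$. By (4), $W^0$ has at most $t+75\gamma t$ neighbours outside $W$, so there are $k$ colours that appear on none of them. Since $|W^0|\le6t$, we can colour $W^0$ with these, using each at most $c$ times. Finally, by (4) and \ref{reduce}, the colouring extends to $W^-$ and to $W^+$; in each case we take $D'$ to be the set of neighbours in $W^0$. So $G$ is not a counterexample. This proves \ref{strong}, and hence \ref{main}.~\bbox

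\section{Remarks}

Kawarabayashi and Mohar~\cite{KM} were the first to colour graphs with no $K_{t+1}$ minor using $O(t)$ colours and clustering bounded in terms of $t$. The degree bound in~\cite{EKKOS} is $O(t^2\log t)$. Van den Heuvel and Wood~\cite{HW} reduced it to $t-1$, and showed that $2t$ colours suffice with clustering $\lceil(t-1)/2\rceil$, for $t\ge3$. A proof of \ref{DEMW} was announced by Dvo\v r\'ak and Norin~\cite{DN} before that of~\cite{DEMW}.

Several of our methods are borrowed. In \ref{almost}, the idea of enlarging an old part when no new part can be made comes from the fractional colouring theorem of Reed and Seymour~\cite{ReedSeymour}, and the use of minimal connected sets comes from~\cite{HW}. In \ref{weight} we join up disjoint clique minors found among uncoloured vertices; a similar step occurs in the proof of the linear list Hadwiger conjecture~\cite{list} (see the account in~\cite{PW}). Reduction to small graphs, with a constant factor loss, is due to Delcourt and Postle~\cite{DP}. The lemma \ref{clique} descends from~\cite[2.2]{EKKOS}. The proof of \ref{sample} follows the cut-counting method of Karger~\cite{Karger}, combined with double sampling, and playing the cut-matching game in disjoint random subgraphs is an idea of Rao and Zhou~\cite{RZ}.

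The proof of \ref{almost} works for all $t\ge1$. With $m=1$ it shows that for any weighting of the vertices, after deleting at most an $\eps$ proportion of the weight, we can colour with just $t$ colours and clustering $O(\eps^{-2})$. So we may give up either a few vertices or a few colours. Must we give up anything? That is, is there an absolute constant $c$ such that every graph with no $K_{t+1}$ minor can be coloured with $t$ colours and clustering $c$? This would contain both \ref{DEMW} and \ref{main}.

\begin{thebibliography}{99}

\bibitem{AST} N.~Alon, P.~Seymour and R.~Thomas, ``A separator theorem for nonplanar graphs'', {\em J. Amer. Math. Soc.}, 3 (1990), 801--808.

\bibitem{BT} B.~Bollob\'as and A.~Thomason, ``Highly linked graphs'', {\em Combinatorica}, 16 (1996), 313--320.

\bibitem{CGGHK} K.~Censor-Hillel, M.~Ghaffari, G.~Giakkoupis, B.~Haeupler and F.~Kuhn, ``Tight bounds on vertex connectivity under sampling'', {\em ACM Trans. Algorithms}, 13(2) (2017), Article 19.

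\bibitem{DP} M.~Delcourt and L.~Postle, ``Reducing linear Hadwiger's conjecture to coloring small graphs'', arXiv:2108.01633.

\bibitem{DEMW} V.~Dujmovi\'c, L.~Esperet, P.~Morin and D.~R. Wood, ``Proof of the clustered Hadwiger conjecture'', arXiv:2306.06224.

\bibitem{DN} Z.~Dvo\v r\'ak and S.~Norin, ``Islands in minor-closed classes. I. Bounded treewidth and separators'', arXiv:1710.02727.

\bibitem{EKKOS} K.~Edwards, D.~Y. Kang, J.~Kim, S.~Oum and P.~Seymour, ``A relative of Hadwiger's conjecture'', {\em SIAM J. Discrete Math.}, 29 (2015), 2385--2388.

\bibitem{hadwiger} H.~Hadwiger, ``\"Uber eine Klassifikation der Streckenkomplexe'', {\em Vierteljschr. Naturforsch. Ges. Z\"urich}, 88 (1943), 133--142.

\bibitem{HW} J.~van den Heuvel and D.~R. Wood, ``Improper colourings inspired by Hadwiger's conjecture'', {\em J. London Math. Soc.}, 98 (2018), 129--148.

\bibitem{KR} N.~J. Kalton and J.~W. Roberts, ``Uniformly exhaustive submeasures and nearly additive set functions'', {\em Trans. Amer. Math. Soc.}, 278 (1983), 803--816.

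\bibitem{Karger} D.~R. Karger, ``Random sampling in cut, flow, and network design problems'', {\em Math. Oper. Res.}, 24 (1999), 383--413.

\bibitem{KM} K.~Kawarabayashi and B.~Mohar, ``A relaxed Hadwiger's conjecture for list colorings'', {\em J. Combin. Theory, Ser. B}, 97 (2007), 647--651.

\bibitem{KRV} R.~Khandekar, S.~Rao and U.~Vazirani, ``Graph partitioning using single commodity flows'', {\em J. ACM}, 56(4) (2009), Article 19.

\bibitem{Kostochka} A.~V. Kostochka, ``Lower bound of the Hadwiger number of graphs by their average degree'', {\em Combinatorica}, 4 (1984), 307--316.

\bibitem{Mader} W.~Mader, ``Existenz $n$-fach zusammenh\"angender Teilgraphen in Graphen gen\"ugend grosser Kantendichte'', {\em Abh. Math. Sem. Univ. Hamburg}, 37 (1972), 86--97.

\bibitem{NP} S.~Norin and L.~Postle, ``Connectivity and choosability of graphs with no $K_t$ minor'', {\em J. Combin. Theory, Ser. B}, 158 (2023), 283--300; arXiv:2004.10367.

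\bibitem{NPS} S.~Norin, L.~Postle and Z.-X. Song, ``Breaking the degeneracy barrier for coloring graphs with no $K_t$ minor'', {\em Adv. Math.}, 422 (2023), 109020.

\bibitem{NS} S.~Norin and R.~Steiner, preprint proving the linear Hadwiger conjecture, October 2026.

\bibitem{counter} OpenAI, ``A counterexample to Hadwiger's conjecture'', preprint, 2026, github.com/openai/math.

\bibitem{list} OpenAI, ``A linear list-coloring bound in terms of the Hadwiger number'', preprint, 2026, github.com/openai/math.

\bibitem{PW} L.~Postle and D.~R. Wood, ``Every $K_{t+1}$-minor-free graph is $30t$-colourable'', arXiv:2612.07294 (the version of December 7, 2026 has the bound $200t$).

\bibitem{RZ} S.~Rao and S.~Zhou, ``Edge disjoint paths in moderately connected graphs'', {\em SIAM J. Comput.}, 39 (2010), 1856--1887.

\bibitem{ReedSeymour} B.~Reed and P.~Seymour, ``Fractional colouring and Hadwiger's conjecture'', {\em J. Combin. Theory, Ser. B}, 74 (1998), 147--152.

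\bibitem{RS} N.~Robertson and P.~Seymour, ``Graph minors. X. Obstructions to tree-decomposition'', {\em J. Combin. Theory, Ser. B}, 52 (1991), 153--190.

\bibitem{RST} N.~Robertson, P.~Seymour and R.~Thomas, ``Hadwiger's conjecture for $K_6$-free graphs'', {\em Combinatorica}, 13 (1993), 279--361.

\bibitem{TW} R.~Thomas and P.~Wollan, ``An improved linear edge bound for graph linkages'', {\em European J. Combin.}, 26 (2005), 309--324.

\bibitem{Thomason} A.~Thomason, ``An extremal function for contractions of graphs'', {\em Math. Proc. Cambridge Philos. Soc.}, 95 (1984), 261--265.

\end{thebibliography}
\end{document}
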